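\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\e{\mathrm e}
\newcommand\La{\Lambda}
\newcommand\Om{\Omega}
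\newcommand\eps{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{Rapid cooling of gapped quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A translation invariant quantum spin chain is coupled to a bath at zero temperature, described by the Lindblad generator of Ding, Chen, and Lin. It is shown that if the infinite chain has only one translation invariant ground state, and this state is gapped, then weak coupling to a bath of sufficiently large fixed range drives a ring of $L$ spins from any initial state to its ground state in time $O(\ln L)$. For every other chain, each such bath needs time at least $L^{1-\eps}$.
\end{abstract}

\keywords{Gapped spin chains, dissipative state preparation, Lindblad dynamics, rapid mixing}
\subjclass[2020]{82B10, 82C10, 81S22}

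\maketitle
\tableofcontents

\section{Introduction}

A sample in contact with a very cold reservoir is expected to settle into its ground state. This can take an extremely long time, as it does for glasses, so one would like to know for which Hamiltonians cooling is fast. Gapped spin chains are natural candidates. Their ground states obey an area law \cite{H07}, can be computed in polynomial time \cite{LVV}, and are short-range entangled \cite{DFC}. These are static facts, however. They do not say whether a bath, which knows nothing about the ground state, will find it.

Ding, Chen, and Lin \cite{DCL} proposed a Lindblad generator that models such a bath and can be run on a quantum computer. Its jump operators are local observables, filtered in frequency so that they can only lower the energy. The ground state is then stationary, and the whole difficulty is to bound the time needed to reach it. For this generator and its relatives the following is known.

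\begin{enumerate}
\item Zhan et al.\ \cite{Zhan} proved that the time is logarithmic in the volume for weakly interacting spin and fermion systems, and they analyzed quasi-free models. They also found logarithmic scaling numerically in interacting chains. This is the work closest to ours. Its proofs for interacting systems are perturbative.

\item Ground states of frustration-free Hamiltonians are the stationary states of specially designed local generators \cite{VWC}. A general gapped chain is not frustration-free.

\item At a fixed positive temperature, the Davies generator of a commuting translation invariant chain mixes rapidly \cite{Bardet}. For general chains, Bergamaschi and Chen \cite{BC} proved that the Gibbs sampler of \cite{CKG} has a spectral gap independent of the volume. The constants in these results deteriorate as the temperature goes to zero.

\item Chen, Huang, Preskill, and Zhou \cite{CHPZ} studied the local minima in which cooling can get stuck, and excluded suboptimal ones for a specially constructed family of Hamiltonians.
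\end{enumerate}

To our knowledge, no bound on the cooling time, not even a polynomial one, was available for general gapped chains. In this article we determine exactly which translation invariant chains can be cooled rapidly. Here is an informal version of the main result, Theorem~\ref{thm:main}.

\begin{theorem*}[Rapid cooling, informal]
Consider a translation invariant spin chain with a finite range interaction. Suppose the infinite chain has exactly one translation invariant ground state, and that this state is gapped. Couple a ring of $L$ spins, with small strength $\kappa$, to a zero temperature bath of large enough range and bandwidth, all independent of $L$. Then for every initial state the probability of not being in the ground state at time $t$ is at most
\[
L\,\e^{-c\kappa t}.
\]
If the hypothesis on the infinite chain fails, then for every such bath and every $\eps>0$ the mixing time exceeds $L^{1-\eps}$ for large $L$.
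\end{theorem*}

The Hamiltonian need not be frustration-free, commuting, or close to a solvable model. In particular, by recent work on the Haldane gap \cite{OpenAI,Tasaki}, the theorem applies to the spin-one Heisenberg antiferromagnet.

The proof adapts the mechanism used by Elgart and Klein \cite{EK} to establish slow propagation of information in the random XXZ chain. They combine three observations. The coupling across a cut acts only on states with a particle near the cut, so the chain decouples at an empty buffer zone. Among sufficiently many candidate buffers, one is empty. Finally, each decoupled piece that contains a particle uses up a fixed amount of energy.

In \cite{EK} the particles are down spins and the total energy is bounded. We define particles through the disentangling automorphism of De Roeck, Fraas, and Carvalho \cite{DFC}, and our initial states may have a positive density of them, so that no buffer need be empty. We therefore average over the position of the cut instead of selecting it. Cutting the chain into blocks of length $m$ then costs only $O(1/m)$ per particle, while each occupied block carries at least the energy of the gap. This leads to the conclusion that emptying long blocks removes a fixed fraction of the energy. The bath cannot perform this operation, but we show that the operation can only succeed if energy-lowering transitions of the kind the bath does perform are present at a proportional rate. From there we build a quasi-local observable that decays exponentially under the dissipative evolution.

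Several other ideas are borrowed. Averaging over blocks goes back to Knabe \cite{Knabe}. Writing a gapped Hamiltonian as a sum of terms that annihilate the ground state is due to Hastings \cite{H06} and Kitaev \cite{Kitaev}, and relative bounds for such sums are central to \cite{BH}. Our correction to the energy is a form of the time averaging in Davies' weak coupling theory \cite{Davies}, and resembles the modified functionals of hypocoercivity \cite{Villani}.

The result has limitations. It is one-dimensional, it requires weak coupling, and the range of the bath comes from a compactness argument. The last feature reflects a real obstruction: the range cannot be bounded in terms of the gap and the size of the interaction (Remark~\ref{rem:ising}).

Section~\ref{sec:model} introduces the chain and the bath, recalls the result of \cite{DFC}, and states Theorem~\ref{thm:main}. Section~\ref{sec:key} develops the decoupling estimates. The two parts of the theorem are proved in Sections~\ref{sec:fast} and~\ref{sec:slow}.

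The letters $C$ and $c$ stand for positive constants that may change at each occurrence. They never depend on $L$, on times, on lattice sites, or on states. We write $O(r^{-\infty})$ for a quantity bounded by $C_pr^{-p}$ for every $p$.

\section{The model, gapped ground states, and the main result}\label{sec:model}

\subsection{Model description}

Each site of $\Z$ carries a copy of $\C^d$, $d\ge2$. For $X\subset\Z$ let $\cA_X$ be the $C^*$-algebra of observables supported in $X$. Let $\cA=\cA_\Z$, and let $\theta_x$ be the translation by $x$. We set
\[
[X]_r=\{y\in\Z:\dist(y,X)\le r\},\qquad [x]_r=[\{x\}]_r,\qquad \scal{x}=1+\abs{x}.
\]

Fix $h=h^*\in\cA_{[0,r_0]}$ and put $h_x=\theta_x(h)$. The dynamics $\tau_t$ of the infinite chain is generated by $i[H,\cdot\,]$, where $[H,A]$ stands for $\sum_x[h_x,A]$. On the ring $\Z_L=\Z/L\Z$, with $L$ large, we have the Hamiltonian $H^L=\sum_{x\in\Z_L}h_x$, its lowest eigenvalue $E_L$, and its dynamics $\tau^L_t$.

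For $f\in C_c^\infty(\R)$ define $\check f$ by $f(\nu)=\int\check f(t)\e^{i\nu t}\,dt$. Given an observable $K$, set
\begin{equation}\label{eq:D}
\cD_K(A)=K^*AK-\tfrac12(K^*KA+AK^*K)=\tfrac12\bigl(K^*[A,K]+[K^*,A]K\bigr).
\end{equation}

\begin{definition}
A bath consists of a range $R\in\N$, a filter $g\in C_c^\infty((-\infty,0))$, and a coupling $\kappa>0$. Let $(A_a)$ be an orthonormal basis of $\cA_{[0]_R}$ for the normalized Hilbert--Schmidt inner product, and let $A_{x,a}=\theta_x(A_a)$. The jump operators and the generator on the ring are
\begin{equation}\label{eq:LL}
K^L_{x,a}=\int\check g(t)\,\tau^L_t(A_{x,a})\,dt,\qquad
\cL^L=i[H^L,\cdot\,]+\kappa\sum_{x\in\Z_L}\sum_a\cD_{K^L_{x,a}}.
\end{equation}
A state $\rho$ on the ring evolves to $\rho_t=\rho\circ\e^{t\cL^L}$.
\end{definition}

This is the generator of \cite{DCL,Zhan}, with couplings to all observables of range $R$. It does not depend on the choice of basis. The mixing time is
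\[
T_L=\inf\{t\ge0:\ \Delta_L(t)\le\tfrac12\},\qquad \Delta_L(t)=\tfrac12\sup_{\rho,\rho'}\norm{\rho_t-\rho'_t},
\]
where the norm of a functional is the trace norm of its density matrix.

Fix $\eta>0$ with $\supp g\subset(-\infty,-\eta]$. The matrix element of $K^L_{x,a}$ from an eigenvector of energy $E$ to one of energy $E'$ is $g(E'-E)$ times that of $A_{x,a}$. Thus, if $\cS_L$ is the spectral subspace of $H^L$ for $[E_L,E_L+\eta)$, we have
\begin{equation}\label{eq:dark}
K^L_{x,a}\cS_L=\{0\}.
\end{equation}
States supported in $\cS_L$ therefore evolve unitarily, and ground state vectors are stationary.

\subsection{Gapped ground states}

A state $\omega$ on $\cA$ is a ground state if $\omega(A^*[H,A])\ge0$ for all local $A$. It is gapped if, for some $\gamma>0$ and all local $A$,
\begin{equation}\label{eq:gap}
\omega(A^*[H,A])\ge\gamma\bigl(\omega(A^*A)-\abs{\omega(A)}^2\bigr).
\end{equation}
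A translation invariant state $\varphi$ is a ground state if and only if it minimizes $\varphi(h)$ among translation invariant states \cite[Theorem 6.2.58]{BR}.

\begin{definition}
We say that Condition $\cG$ holds if the infinite chain has exactly one translation invariant ground state, and this state is gapped.
\end{definition}

We will use the following result, which is \cite[Theorem 2.1]{DFC}.

\begin{theorem}[Short-range entanglement]\label{thm:DFC}
Let $\omega$ satisfy \eqref{eq:gap} for a bounded finite range interaction on $\Z$. Then $\omega=\phi\circ\alpha$, where $\phi$ is a pure product state and $\alpha$ is the time-one evolution of a time-dependent interaction $\Phi(t)$, indexed by finite intervals $I$, with $\norm{\Phi_I(t)}\le C\e^{-c\abs I}$.
\end{theorem}

In particular $\omega$ is pure. The Lieb--Robinson bound \cite{NSY} gives
\begin{equation}\label{eq:LRalpha}
\dist\bigl(\alpha^{\pm1}(A),\cA_{[X]_r}\bigr)\le C\abs X\e^{-cr}\norm A\qquad\text{for }A\in\cA_X.
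\end{equation}

\subsection{Rapid cooling}

\begin{theorem}[Rapid cooling]\label{thm:main}\leavevmode
\begin{enumerate}[\rm(i)]
\item Assume Condition $\cG$. There exist $R_0\in\N$ and a compact interval $J\subset(-\infty,0)$ such that, for every range $R\ge R_0$ and every filter $g$ without zeros in $J$, there are $\kappa_0,c>0$ with the following property. If $0<\kappa\le\kappa_0$ and $L$ is sufficiently large (depending on the bath), then $E_L$ is a simple eigenvalue of $H^L$, and its eigenprojection $P_L$ satisfies
\begin{equation}\label{eq:main}
\rho_t(1-P_L)\le L\,\e^{-c\kappa t}\qquad\text{for all states }\rho\text{ and all }t\ge0.
\end{equation}
In particular, $T_L\le (c\kappa)^{-1}\ln(16L)$.

\item If Condition $\cG$ fails, then for every bath and every $\eps\in(0,1)$ we have $T_L\ge L^{1-\eps}$ for all sufficiently large $L$.
\end{enumerate}
\end{theorem}

Condition $\cG$ holds for the AKLT chain \cite{AKLT}. For the spin-one Heisenberg chain, $h=\mathbf S_0\cdot\mathbf S_1$, the computer-assisted result of \cite{OpenAI} states that long even rings have a simple ground state and a gap bounded below uniformly in $L$. Any limit of these ground states is translation invariant and satisfies \eqref{eq:gap}. Tasaki \cite{Tasaki} proved that this chain has only one translation invariant ground state. Given these two results, we obtain:

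\begin{corollary}
The conclusions of Theorem~\ref{thm:main}\,{\rm(i)} hold for the spin-one antiferromagnetic Heisenberg chain.
\end{corollary}

\begin{remark}\label{rem:ising}
Let $h=-\sigma^z_0\sigma^z_1-b\,\sigma^z_0$ with $0<b\le1$. Condition $\cG$ holds, the ground state has all spins up, and $\gamma\ge4$. Starting from all spins down, flipping a nonempty set of at most $2R+1$ spins changes the energy by at least $4-2b(2R+1)$. If $b(2R+1)<2$, this state is annihilated by all jump operators, so $T_L=\infty$. Hence $R_0\to\infty$ as $b\to0$.
\end{remark}

\section{Key proof ingredients}\label{sec:key}

\subsection{Preliminaries}

For $A\in\cA$, $x\in\Z$, and $p\in\N$, let
\[
\norm A_{x,p}=\norm A+\sup_{r\ge0}\,\scal r^p\dist(A,\cA_{[x]_r}).
\]
Let $\cA_\infty$ consist of the observables for which all these norms are finite. A family $X=(X_x)_{x\in\Z}$ is \emph{almost local} if $\sup_x\norm{X_x}_{x,p}<\infty$ for each $p$. A family may carry a second index taking finitely many values, which is then included in all sums. The normalized partial trace $\mathbb E_S:\cA\to\cA_S$ satisfies $\norm{A-\mathbb E_SA}\le2\dist(A,\cA_S)$. For $f\in C_c^\infty(\R)$ we write
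\[
A^f=\int\check f(t)\,\tau_t(A)\,dt,\qquad\text{so that}\qquad (A^f)^{f'}=A^{ff'}.
\]
Given a bath, the jump operators of the infinite chain are $K_{x,a}=A_{x,a}^g$. For $A\in\cA_\infty$ we set
\[
\cL A=i[H,A]+\kappa\,\cD A,\qquad \cD A=\sum_{y,a}\cD_{K_{y,a}}(A).
\]

We use the following standard facts (see \cite{NSY,BDN}).

\begin{enumerate}[(a)]
\item Almost locality is preserved by sums, products, adjoints, and $[H,\cdot\,]$. If $X,Y$ are almost local, then $\norm{[X_x,Y_y]}=O(\scal{x-y}^{-\infty})$. By \eqref{eq:D}, it follows that $\bigl(\sum_y\cD_{Y_y}(X_x)\bigr)_x$ is almost local.

\item The Lieb--Robinson bound gives $\norm{\tau_t(A)}_{x,p}\le C_p\scal t^p\norm A_{x,p}$. Hence almost locality is preserved by $A\mapsto\int k(t)\tau_t(A)\,dt$ whenever $k(t)=O(\scal t^{-\infty})$. By \eqref{eq:LRalpha} it is also preserved by $\alpha^{\pm1}$.

\item Define $K^{(r)}_{x,a}\in\cA_{[x]_r}$ like $K_{x,a}$, using only the terms $h_y$ supported in $[x]_r$. By the Lieb--Robinson bound, uniformly in $L>2r+1$,
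\begin{equation}\label{eq:Kr}
\norm{K_{x,a}-K^{(r)}_{x,a}}=O(r^{-\infty})\quad\text{and}\quad\norm{K^L_{x,a}-K^{(r)}_{x,a}}=O(r^{-\infty}).
\end{equation}

\item In the GNS representation of a ground state, with cyclic vector $\Om$ and Hamiltonian $H\ge0$, we have $A^f\Om=f(H)A\Om$. Moreover, $A^f$ maps the spectral subspace of $H$ for a compact set $\Sigma$ into the one for $\Sigma+\supp f$. In particular, $A^f\Om=0$ if $\supp f\subset(-\infty,0)$.
\end{enumerate}

\subsection{Particles}

From here to the end of Section~\ref{sec:fast} we assume Condition $\cG$, and work in the GNS representation of the translation invariant ground state $\omega$. Thus $H\Om=0$, and $H\ge\gamma$ on $\Om^\perp$. All vectors will be taken from
\[
\cV=\cA_\infty\Om,
\]
a space invariant under $\cA_\infty$, $H$, $\e^{itH}$, and $f(H)$ for $f\in C_c^\infty(\R)$.

An almost local family $X$ is called \emph{null} if $X_x\Om=0$ for all $x$. For $\psi=A\Om\in\cV$ we then have $\sum_x\norm{X_x\psi}=\sum_x\norm{[X_x,A]\Om}<\infty$, and we set
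\[
X[\psi]=\sum_x\scal{\psi,X_x\psi}.
\]

Choose a real even $f\in C_c^\infty((-\gamma,\gamma))$ with $f(0)=1$, and let $\hat h_x=h_x^f-\omega(h)$. This family is self-adjoint, translation covariant, and null by (d). For $A\in\cA_\infty$ we have $\sum_x[\tau_t(h_x),A]=\tau_t([H,\tau_{-t}(A)])=[H,A]$. Consequently,
\begin{equation}\label{eq:hhat}
\sum_x[\hat h_x,A]=[H,A]\qquad\text{and}\qquad\sum_x\hat h_x\psi=H\psi\quad\text{for }\psi\in\cV.
\end{equation}
We write $H[\psi]=\scal{\psi,H\psi}=\hat h[\psi]$.

Let $\alpha$ be as in Theorem~\ref{thm:DFC}, and put $\cB_S=\alpha^{-1}(\cA_S)$. The algebras $\cB_{\{x\}}$ define a second tensor product structure on $\cA$, for which $\omega$ is a pure product state. In this structure we choose at each site a basis $|0\rangle,\dots,|d-1\rangle$ such that $\omega$ is given by $|0\rangle$, and we regard the other basis vectors as particles. For finite $S$ let
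\[
P_+^S=\bigotimes_{x\in S}|0\rangle\langle0|\in\cB_S,\qquad P_-^S=1-P_+^S,\qquad \cN_x=P_-^{\{x\}}.
\]
The family $\cN$ is null, and $P_-^S\le\sum_{x\in S}\cN_x$. If $Z=Z^*\in\cB_S$ and $Z\Om=0$, then
\begin{equation}\label{eq:Z}
Z=P_-^SZP_-^S,\qquad\text{so}\qquad\pm Z\le\norm Z\sum_{x\in S}\cN_x.
\end{equation}

For any $S\subset\Z$, let $\Pi_S:\cA\to\cB_S$ be the map that evaluates the tensor factor $\cB_{S^c}$ in the state $\omega$. It is a contraction, it preserves adjoints, and it is the identity on $\cB_S$. It maps $\cB_{S'}$ into $\cB_{S\cap S'}$, and $\Pi_\emptyset=\omega$. The vector $\Pi_S(A)\Om$ is the orthogonal projection of $A\Om$ onto the closure of $\cB_S\Om$, so $A\Om=0$ implies $\Pi_S(A)\Om=0$.

\begin{lemma}\label{lem:rel}
Let $X$ be a self-adjoint null family. Then $X_x=\sum_{r\ge0}X_{x,r}$, where $X_{x,r}\in\cB_{[x]_r}$ is self-adjoint, $X_{x,r}\Om=0$, and $\eps_r:=\sup_x\norm{X_{x,r}}=O(\scal r^{-\infty})$. Moreover,
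\begin{equation}\label{eq:rel}
\sum_x\abs{\scal{\psi,X_x\psi}}\le C_X\,\cN[\psi]\quad\text{for }\psi\in\cV,\qquad C_X=\sum_{r\ge0}(2r+1)\eps_r.
\end{equation}
We have $C_X\to0$ along any sequence of such families for which each $\sup_x\norm{X_x}_{x,p}$ stays bounded and $\sup_x\norm{X_x}\to0$.
\end{lemma}

\begin{proof}
Take $X_{x,0}=\Pi_{\{x\}}X_x$ and $X_{x,r}=\Pi_{[x]_r}X_x-\Pi_{[x]_{r-1}}X_x$ for $r\ge1$. The decay of $\eps_r$ follows from (b) and
\begin{equation}\label{eq:Piapprox}
\norm{A-\Pi_SA}\le2\dist(\alpha(A),\cA_S).
\end{equation}
The bound \eqref{eq:rel} follows from \eqref{eq:Z}. Since $\eps_r\le2\sup_x\norm{X_x}$, the last statement follows by dominated convergence.
\end{proof}

\subsection{Decoupling}

A \emph{block} is a finite interval $B=[a,b]\subset\Z$. The particles near its two cuts are counted by
\[
\cN_{\partial B}=\sum_{u\in\Z}\bigl(\scal{u-a}^{-12}+\scal{u-b}^{-12}\bigr)\cN_u.
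\]
The next lemma plays the role of the decoupling at empty buffers in \cite{EK}: the cost of cutting out a block, or of emptying it, is controlled by $\cN_{\partial B}$.

\begin{lemma}\label{lem:cut}
Let $X$ be a self-adjoint null family. For every block $B$ the series
\[
X^B=\sum_x\Pi_BX_x\in\cB_B\qquad\text{and}\qquad\sum_x(\Pi_{B^c}X_x-X_x)
\]
converge in norm. With $C$ independent of $B$, we have
\begin{align}
\pm\Bigl(X^B-\sum_{x\in B}X_x\Bigr)&\le C\cN_{\partial B},\label{eq:cut1}\\
\pm\Bigl(\sum_x(\Pi_{B^c}X_x-X_x)+\sum_{x\in B}X_x\Bigr)&\le C\cN_{\partial B}.\label{eq:cut2}
\end{align}
\end{lemma}

\begin{proof}
Insert the decomposition of Lemma~\ref{lem:rel}. If $[x]_r\subset B$, then $\Pi_BX_{x,r}=X_{x,r}$ and $\Pi_{B^c}X_{x,r}=\omega(X_{x,r})=0$. If $[x]_r\subset B^c$, the same holds with $B$ and $B^c$ exchanged. In both cases the pair $(x,r)$ contributes nothing to \eqref{eq:cut1} or \eqref{eq:cut2}.

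In the remaining case $[x]_r$ contains an endpoint $e$ of $B$, which for given $e$ and $r$ happens for $2r+1$ values of $x$. The contribution of $(x,r)$ is then a self-adjoint element of $\cB_{[x]_r}$ that annihilates $\Om$ and has norm at most $2\eps_r$. This proves convergence. By \eqref{eq:Z}, both left sides are bounded by
\[
\sum_{e\in\{a,b\}}\sum_u\cN_u\sum_{r\ge\abs{u-e}/2}2(2r+1)\eps_r\le C\cN_{\partial B}.\qedhere
\]
\end{proof}

The algebra $\cB_B$ acts faithfully on $\cB_B\Om\subset\cV$, and
\begin{equation}\label{eq:XB}
\scal{\psi,X^B\psi}=X[\psi]\qquad\text{for }\psi\in\cB_B\Om.
\end{equation}
The pigeonhole principle will enter through the following averaged form. Each site lies in $m$ blocks of length $m$, but is an endpoint of at most two. Thus, with $C$ independent of $m$,
\begin{equation}\label{eq:pigeon}
\sum_{\abs B=m}\sum_{x\in B}\scal{\psi,X_x\psi}=mX[\psi],\qquad\sum_{\abs B=m}\scal{\psi,\cN_{\partial B}\psi}\le C\cN[\psi].
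\end{equation}

\subsection{Consequences of decoupling}

Uniqueness of the translation invariant ground state is used only in the next lemma.

\begin{lemma}\label{lem:dense}
For every $\eps>0$ there are $c_\eps>0$ and $m_\eps\in\N$ such that, for all blocks $B$ of length $m\ge m_\eps$ and all unit vectors $\psi\in\cB_B\Om$,
\[
\cN[\psi]\ge\eps m\quad\Longrightarrow\quad H[\psi]\ge c_\eps m.
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are blocks $B_k$ of lengths $m_k\to\infty$ and unit vectors $\psi_k\in\cB_{B_k}\Om$ with $\cN[\psi_k]\ge\eps m_k$ and $H[\psi_k]=o(m_k)$. Let $\varphi_{k,x}(A)=\scal{\psi_k,\theta_x(A)\psi_k}$. After passing to a subsequence, $m_k^{-1}\sum_{x\in B_k}\varphi_{k,x}$ converges weakly$^*$ to a translation invariant state $\varphi$. Since $\norm{\cN_{\partial B}}\le C$, it follows from \eqref{eq:cut1} and \eqref{eq:XB} that $\varphi(\hat h_0)=0$.

Every translation invariant state vanishes on $[H,h]=\sum_y[h_y,h_0]$, because $[h_y,h_0]$ is a translate of $-[h_{-y},h_0]$. Applying this to $\varphi\circ\tau_t$, we see that $\varphi(\tau_t(h))$ is constant in $t$. Hence $0=\varphi(\hat h_0)=\varphi(h)-\omega(h)$. So $\varphi$ minimizes the mean energy, and $\varphi=\omega$ by Condition $\cG$.

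We claim that for every self-adjoint $A\in\cA$,
\begin{equation}\label{eq:extreme}
\frac1{m_k}\sum_{x\in B_k}\abs{\varphi_{k,x}(A)-\omega(A)}\to0.
\end{equation}
Let $S_k$ be the set of $x\in B_k$ with $\varphi_{k,x}(A)\ge\omega(A)$. Any limit point of $m_k^{-1}\sum_{x\in S_k}\varphi_{k,x}$ is a positive functional dominated by the pure state $\omega$, and is therefore a multiple of $\omega$. The multiple is the corresponding limit of $\abs{S_k}/m_k$. Thus the part of the sum in \eqref{eq:extreme} over $S_k$ tends to zero. The same argument applies to $B_k\setminus S_k$, proving the claim.

The observables $\theta_{-x}(\cN_x)$, $x\in\Z$, form a norm precompact set by almost locality, and $\omega$ vanishes on them. Covering this set by finitely many small balls and using \eqref{eq:extreme}, we get
\[
\frac{\cN[\psi_k]}{m_k}=\frac1{m_k}\sum_{x\in B_k}(\varphi_{k,x}-\omega)\bigl(\theta_{-x}(\cN_x)\bigr)\to0,
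\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:energy}
There is $c_0>0$ such that $H[\psi]\ge c_0\,\cN[\psi]$ for all $\psi\in\cV$.
\end{proposition}

\begin{proof}
Let $\abs B=m\ge m_\eps$, and let $\psi\in\cB_B\Om$ be a unit vector orthogonal to $\Om$. If $\cN[\psi]<\eps m$, the gap gives $H[\psi]\ge\gamma\ge\gamma\cN[\psi]/(\eps m)$. Otherwise Lemma~\ref{lem:dense} gives $H[\psi]\ge c_\eps m\ge c_\eps\cN[\psi]$. Neither form depends on the component of $\psi$ along $\Om$, so by \eqref{eq:XB},
\[
\hat h^B\ge\min\Bigl\{\frac\gamma{\eps m},c_\eps\Bigr\}\sum_{x\in B}\cN_x.
\]
Summing \eqref{eq:cut1} over all blocks of length $m$ and using \eqref{eq:pigeon}, we obtain
\[
mH[\psi]\ge\bigl(\min\{\gamma/\eps,\,c_\eps m\}-C\bigr)\cN[\psi]\qquad\text{for all }\psi\in\cV,
\]
with $C$ independent of $\eps$ and $m$. It remains to take $\eps$ small and then $m$ large.
\end{proof}

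The same averaging turns inequalities between extensive quantities into inequalities in $\cA$. For $z\in\Z$ and $\ell\in\N$ let
\[
\chi_z(x)=\bigl(1+\abs{x-z}/\ell\bigr)^{-10},\qquad N_z=\sum_x\chi_z(x)\cN_x.
\]

\begin{lemma}\label{lem:weight}
Let $X$ be a self-adjoint null family. The following holds with constants independent of $z$ and $\ell$.
\begin{enumerate}[\rm(i)]
\item If $s_x\in\R$ and $\abs{s_x}\le\chi_z(x)$, then $\pm\sum_xs_xX_x\le CN_z$.
\item If $X[\psi]\ge b\,\cN[\psi]$ for all $\psi\in\cV$, then $\sum_x\chi_z(x)X_x\ge(b-C\ell^{-1/2})N_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:rel}, \eqref{eq:Z}, and the inequality
\begin{equation}\label{eq:slow}
\chi_z(x)\le\bigl(1+\abs{x-y}/\ell\bigr)^{10}\chi_z(y).
\end{equation}

For (ii), replacing $X$ by $X-b\cN$, we may assume $b=0$. Then $X^B\ge0$ by \eqref{eq:XB}, and \eqref{eq:cut1} gives $\sum_{x\in B}X_x\ge-C\cN_{\partial B}$. Let $m=\lceil\sqrt\ell\,\rceil\le\ell$ and $B_a=[a,a+m-1]$. Multiply the inequality for $B_a$ by $\chi_z(a)/m$ and sum over $a$. Using \eqref{eq:slow}, we find
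\[
\sum_x\bar\chi(x)X_x\ge-\frac Cm\sum_a\chi_z(a)\cN_{\partial B_a}\ge-\frac CmN_z,\qquad\bar\chi(x)=\frac1m\sum_{a:\,x\in B_a}\chi_z(a).
\]
Since $\abs{\bar\chi-\chi_z}\le C(m/\ell)\chi_z$, part (i) completes the proof.
\end{proof}

\section{Proof of rapid cooling}\label{sec:fast}

This section contains the proof of Theorem~\ref{thm:main}\,(i). We first show that the bath removes energy from vectors whose energy is sharply defined, then construct a decaying observable, and finally pass to the ring.

\subsection{Energy loss in a narrow energy interval}

Given a null family $Y$, not necessarily self-adjoint, we regard $Y\psi=(Y_x\psi)_x$ as a square summable sequence of vectors. Norms and inner products of such sequences include the sum over $x$, and functions of $H$ act on each entry. Lemma~\ref{lem:rel}, applied to $(Y_x^*Y_x)$, and Proposition~\ref{prop:energy} give
\begin{equation}\label{eq:Ybound}
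\norm{Y\psi}^2\le C_YH[\psi]\qquad\text{for }\psi\in\cV.
\end{equation}
The families $[H,Y]$ and $Y^f$ are also null.

A vector $\psi\in\cV$ is called \emph{$(E,\delta)$-narrow} if it lies in the spectral subspace of $H$ for $[E-\delta,E+\delta]$.

\begin{lemma}\label{lem:narrow}
Let $Y$ be a null family and $f\in C_c^\infty(\R)$. There is $C$ such that, for all $E\in\R$, $\delta>0$, and $(E,\delta)$-narrow $\psi$,
\begin{align}
\norm{[H,Y]\psi-(H-E)Y\psi}&\le C\delta\,H[\psi]^{1/2},\label{eq:n1}\\
\norm{Y^f\psi-f(H-E)Y\psi}&\le C\delta\,H[\psi]^{1/2}.\label{eq:n2}
\end{align}
\end{lemma}

\begin{proof}
The two differences are
\[
-Y(H-E)\psi\qquad\text{and}\qquad\int\check f(t)\,\e^{itH}Y\bigl(\e^{-itH}-\e^{-itE}\bigr)\psi\,dt.
\]
We have $H[(H-E)\psi]\le\delta^2H[\psi]$ and $H[(\e^{-itH}-\e^{-itE})\psi]\le\delta^2t^2H[\psi]$. Now apply \eqref{eq:Ybound}.
\end{proof}

By \eqref{eq:D} and \eqref{eq:hhat}, for any $K\in\cA_\infty$,
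\begin{equation}\label{eq:DH}
\sum_y\cD_K(\hat h_y)=\Rea\bigl(K^*[H,K]\bigr),
\end{equation}
where $\Rea A=\frac12(A+A^*)$. The rate at which the bath changes the energy is thus described by the self-adjoint null family
\[
F_x=\sum_a\Rea\bigl(K_{x,a}^*[H,K_{x,a}]\bigr).
\]

\begin{lemma}\label{lem:loss}
There exist $R_0\in\N$ and a compact interval $J\subset(-\infty,0)$ with the following property. If $R\ge R_0$ and $g$ has no zeros in $J$, there are $c_1,\delta>0$ such that
\begin{equation}\label{eq:loss}
F[\psi]\le-c_1H[\psi]\qquad\text{for all }E\in\R\text{ and all }(E,\delta)\text{-narrow }\psi.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: emptying blocks lowers the energy.} Let $B=[x,x+m-1]$. In the tensor structure of the algebras $\cB$, define
\[
G_{x,j}=|0\cdots0\rangle\langle j|\in\cB_B\quad\text{for }0\ne j\in\{0,\dots,d-1\}^B,\qquad G_{x,0}=P_-^B.
\]
For fixed $m$ this is a null family, with $\norm{G_{x,j}}\le1$. The operators $|0\cdots0\rangle\langle j|$, including $j=0$, are Kraus operators for $\Pi_{B^c}$, and $\cD_{P_-^B}=\cD_{P_+^B}$. Hence
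\[
\sum_j\cD_{G_{x,j}}(A)=\Pi_{B^c}A-A.
\]
We apply this to $A=\hat h_y$ and sum over $y$, using \eqref{eq:DH} and \eqref{eq:cut2}. We then sum over $x$, using \eqref{eq:pigeon}. The result is
\[
\Rea\scal{G\psi,[H,G]\psi}\le-mH[\psi]+C\cN[\psi],
\]
with $C$ independent of $m$. By Proposition~\ref{prop:energy} we can fix $m$ so that
\begin{equation}\label{eq:reset}
\Rea\scal{G\psi,[H,G]\psi}\le-H[\psi]\qquad\text{for all }\psi\in\cV.
\end{equation}

\emph{Step 2: the relevant frequencies.} Let $\psi$ be $(E,\delta)$-narrow with $\delta\le1$. Let $\mu$ be the sum over $x,j$ of the spectral measures of $H-E$ in the vectors $G_{x,j}\psi$. By \eqref{eq:Ybound} and \eqref{eq:n1} there is $C_1\ge1$, depending only on the chain, such that
\[
\int(1+\nu^2)\,d\mu(\nu)\le C_1H[\psi].
\]
By \eqref{eq:Ybound}, \eqref{eq:n1}, and \eqref{eq:reset}, for $\delta$ small,
\[
\int\nu\,d\mu(\nu)\le-(1-C\delta)H[\psi]\le-\tfrac58H[\psi].
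\]
Put $M=8C_1$ and $I=[-M,-1/M]$. Outside $I$ we have $\nu\ge-(1+\nu^2)/M$. It follows that $\int\nu\,d\mu\ge-M\mu(I)-\frac18H[\psi]$, and so
\[
\mu(I)\ge H[\psi]/(2M).
\]
Let $J=[-2M,-1/(2M)]$, and fix $g_0\in C_c^\infty(\R)$ supported in $J$ and equal to $1$ on $I$. By \eqref{eq:n2}, for $\delta$ small,
\begin{equation}\label{eq:Gg}
\norm{G^{g_0}\psi}^2\ge H[\psi]/(4M).
\end{equation}

\emph{Step 3: passage to local observables.} Let $G'_{x,j}=\mathbb E_{[x]_R}G_{x,j}$. The family $G-G'$ is almost local uniformly in $R$, and its operator norms tend to zero uniformly as $R\to\infty$. By (b) the same is true of $(G-G')^{g_0}$, and this family is null by (d). The last statement of Lemma~\ref{lem:rel} and Proposition~\ref{prop:energy} then provide $R_0$ such that
\[
\norm{(G-G')^{g_0}\psi}^2\le H[\psi]/(16M)\qquad\text{for }R\ge R_0.
\]
Together with \eqref{eq:Gg}, this gives $\norm{(G')^{g_0}\psi}^2\ge H[\psi]/(16M)$.

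Since $\norm{G'_{x,j}}\le1$, we can write $G'_{x,j}=\sum_a\beta_aA_{x,a}$ with $\sum_a\abs{\beta_a}^2\le1$. There are $d^m$ values of $j$, so the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:Ag}
\sum_{x,a}\norm{A_{x,a}^{g_0}\psi}^2\ge\frac{H[\psi]}{16Md^m}.
\end{equation}

\emph{Step 4: the bath.} Suppose $g$ has no zeros in $J$. Then $f=g_0/g$ belongs to $C_c^\infty(\R)$, and $A_{x,a}^{g_0}=K_{x,a}^f$. By \eqref{eq:n2} and \eqref{eq:Ag},
\[
\norm f_\infty\norm{K\psi}\ge\bigl((16Md^m)^{-1/2}-C\delta\bigr)H[\psi]^{1/2}.
\]
Thus $\norm{K\psi}^2\ge cH[\psi]$ for all small $\delta$, with $c$ independent of $\delta$.

By (d), each $K_{x,a}\psi$ lies in the spectral subspace of $H$ for $(-\infty,E+\delta-\eta]$. Using \eqref{eq:Ybound} and \eqref{eq:n1} once more, we obtain for $\delta<\eta$
\[
F[\psi]\le\scal{K\psi,(H-E)K\psi}+C\delta H[\psi]\le\bigl(-(\eta-\delta)c+C\delta\bigr)H[\psi].
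\]
This proves \eqref{eq:loss} when $\delta$ is small enough.
\end{proof}

\subsection{A decaying observable}

Fix $R$ and $g$ as in Lemma~\ref{lem:loss}. For general vectors the energy need not decrease monotonically, because different frequencies interfere. A small correction to the energy removes this effect.

\begin{lemma}\label{lem:lyap}
There are $\kappa_0,c_2>0$ such that for $0<\kappa\le\kappa_0$ the following holds. There exist $\ell\in\N$ and a self-adjoint null family $w$ such that $W_z=\sum_x\chi_z(x)w_x$ satisfies
\begin{equation}\label{eq:lyap}
W_z\ge\tfrac{c_0}4\,\cN_z\qquad\text{and}\qquad\sum_x\chi_z(x)\,\cL w_x\le-c_2\kappa\,W_z\qquad\text{for all }z\in\Z.
\end{equation}
\end{lemma}

\begin{proof}
With $\delta$ as in Lemma~\ref{lem:loss}, take a real $f\in C_c^\infty((-\delta,\delta))$ with $\int f^2=1$. Then $q(t)=2\pi\abs{\check f(t)}^2$ is an even, rapidly decaying probability density. Set
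\[
\bar F_x=\int q(t)\,\tau_t(F_x)\,dt.
\]
For $\psi\in\cV$ the vector $\psi_E=f(H-E)\psi$ is $(E,\delta)$-narrow. Plancherel's theorem and the spectral theorem give
\[
\int\scal{\psi_E,F_x\psi_E}\,dE=\scal{\psi,\bar F_x\psi},\qquad\int H[\psi_E]\,dE=H[\psi].
\]
By \eqref{eq:rel} and Proposition~\ref{prop:energy} we may sum over $x$ under the integral. Hence \eqref{eq:loss} implies
\begin{equation}\label{eq:Fbar}
\bar F[\psi]\le-c_1H[\psi]\qquad\text{for all }\psi\in\cV.
\end{equation}

Let $k(t)=\int_t^\infty q$ for $t>0$ and $k(t)=-\int_{-\infty}^tq$ for $t<0$. The family $Y_x=\int k(t)\tau_t(F_x)\,dt$ is self-adjoint and null, and an integration by parts gives
\[
i[H,Y_x]=\bar F_x-F_x.
\]
Define $w_x=\hat h_x+\kappa Y_x$. The operators $[H,\cdot\,]$ and $\cD$ map null families to null families, the latter by (a) and because $K_{y,a}\Om=0$. So $\cL w$ is a self-adjoint null family.

By \eqref{eq:hhat} we have $\sum_x\scal{\psi,[H,\hat h_x]\psi}=0$. By \eqref{eq:DH} we have $(\cD\hat h)[\psi]=F[\psi]$. Here the double sum converges absolutely, since
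\[
\abs{\scal{\psi,\cD_{K_{y,a}}(\hat h_x)\psi}}\le\norm{K_{y,a}\psi}\,\norm{[\hat h_x,K_{y,a}]}\,\norm\psi.
\]
Combining these identities with \eqref{eq:Fbar}, \eqref{eq:rel}, and Proposition~\ref{prop:energy}, we get
\[
(\cL w)[\psi]=\kappa\bar F[\psi]+\kappa^2(\cD Y)[\psi]\le-(c_1\kappa-C\kappa^2)H[\psi],\qquad w[\psi]\ge(1-C\kappa)H[\psi].
\]
Thus there is $\kappa_0\in(0,1]$ such that for $\kappa\le\kappa_0$,
\[
-(\cL w)[\psi]\ge\tfrac12c_0c_1\kappa\,\cN[\psi],\qquad w[\psi]\ge\tfrac12c_0\,\cN[\psi].
\]

We now apply Lemma~\ref{lem:weight}, with $\ell$ large depending on $\kappa$. It gives
\[
\sum_x\chi_z(x)\cL w_x\le-\tfrac14c_0c_1\kappa N_z,\qquad\tfrac14c_0N_z\le W_z\le C_2N_z,
\]
where $C_2$ is independent of $\kappa\le\kappa_0$ and of $\ell$. As $N_z\ge\cN_z$, the lemma follows with $c_2=c_0c_1/(4C_2)$.
\end{proof}

\subsection{Cooling the ring}

Fix $\kappa\le\kappa_0$ and set $\lambda=c_2\kappa$. In this subsection the constants $C$ may depend on $\kappa$. An observable supported on an arc of the ring is identified with an element of $\cA$ by unrolling the arc.

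\begin{lemma}\label{lem:ring}
Let $L$ be large, and let $A$ be supported on an arc of at most $\lceil L/2\rceil$ sites. Then for all states $\rho$ and all $t\ge0$,
\begin{equation}\label{eq:ring}
\abs{\rho_t(A)-\omega(A)}\le C\norm A\bigl(L^{1/2}\e^{-\lambda t/2}+L^{-4}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Identify the observables of the ring with $\cA_\La$, $\La=[1,L]$, and extend $\rho_t$ in any way to a state on $\cA$. Since $\cL^L$ commutes with rotations and $\omega$ is translation invariant, we may assume that the arc is centered in $\La$. Put
\[
S=[L/8,7L/8]\cap\Z,\qquad r=\lfloor L/100\rfloor,\qquad w'_x=\mathbb E_{[x]_r}w_x.
\]

Let $x\in[S]_r$. By \eqref{eq:Kr} and (a), both $\cL^Lw'_x$ and $\cL w_x$ are within $O(L^{-\infty})$ of
\[
i[H,w'_x]+\kappa\sum_{\abs{y-x}\le2r}\sum_a\cD_{K^{(r)}_{y,a}}(w'_x),
\]
an expression that involves no site near the ends of $\La$. For $z\in S$ define
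\[
W'_z=\sum_{\abs{x-z}\le r}\chi_z(x)w'_x\in\cA_\La.
\]
Since $\sum_{\abs{x-z}>r}\chi_z(x)\le CL^{-9}$, we have
\[
\norm{W'_z-W_z}+\Bigl\|\cL^LW'_z-\sum_x\chi_z(x)\cL w_x\Bigr\|\le CL^{-9}.
\]
So \eqref{eq:lyap} yields $\cL^LW'_z\le-\lambda W'_z+CL^{-9}$. It follows that $\frac d{dt}\rho_t(W'_z)\le-\lambda\rho_t(W'_z)+CL^{-9}$. Integrating, and using the first inequality in \eqref{eq:lyap}, we get $\rho_t(\cN_z)\le C(\e^{-\lambda t}+L^{-9})$. Hence
\begin{equation}\label{eq:empty}
\rho_t(P_-^S)\le CL\bigl(\e^{-\lambda t}+L^{-9}\bigr).
\end{equation}

The support of $A$ is at distance at least $L/10$ from $S^c$. By \eqref{eq:LRalpha} and \eqref{eq:Piapprox}, $\norm{A-\Pi_SA}\le CL\e^{-cL}\norm A$. The observable $A'=\Pi_SA-\omega(A)$ satisfies $P_+^SA'P_+^S=0$, so $A'=P_-^SA'+P_+^SA'P_-^S$. The Cauchy--Schwarz inequality gives
\[
\abs{\rho_t(A')}\le4\norm A\,\rho_t(P_-^S)^{1/2},
\]
and \eqref{eq:ring} follows from \eqref{eq:empty}.
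\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(i)}]
We first show that $\dim\cS_L=1$ for large $L$. By \eqref{eq:dark}, the state of any unit vector $\psi\in\cS_L$ has the form $\rho_t$ with $t$ arbitrarily large. So Lemma~\ref{lem:ring} gives
\begin{equation}\label{eq:indist}
\abs{\scal{\psi,A\psi}-\omega(A)}\le CL^{-4}\norm A
\end{equation}
for all $A$ supported on an arc of at most $\lceil L/2\rceil$ sites.

Suppose $\psi_1,\psi_2\in\cS_L$ are orthonormal. We argue as in the no-hiding theorem \cite{BP}. Split the ring into two arcs $X$ and $X'$ of at most $\lceil L/2\rceil$ sites. By polarization, \eqref{eq:indist} gives $\abs{\scal{\psi_1,A\psi_2}}\le CL^{-4}\norm A$ for $A\in\cA_X$. By Uhlmann's theorem, the reduced density matrices $\varrho_1,\varrho_2$ of the two vectors on $X'$ then have fidelity
\[
\norm{\sqrt{\varrho_1}\sqrt{\varrho_2}}_1=\sup_{A\in\cA_X,\ \norm A\le1}\abs{\scal{\psi_1,A\psi_2}}\le CL^{-4}.
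\]
On the other hand, \eqref{eq:indist} for $X'$ gives $\norm{\varrho_1-\varrho_2}_1\le CL^{-4}$, so the fidelity is at least $1-CL^{-4}$. This is impossible for large $L$. Thus $E_L$ is simple and
\[
H^L-E_L\ge\eta(1-P_L).
\]

Let $p(t)=\sup_\rho\rho_t(1-P_L)=\norm{\e^{t\cL^L}(1-P_L)}$. Applying \eqref{eq:ring} and \eqref{eq:indist} to each $h_x$, we obtain
\[
p(t)\le\eta^{-1}\sup_\rho\bigl(\rho_t(H^L)-E_L\bigr)\le C\bigl(L^{3/2}\e^{-\lambda t/2}+L^{-3}\bigr).
\]
So $p(t_0)\le L^{-1}$ for $t_0=9\lambda^{-1}\ln L$ and $L$ large.

The positive operator $\e^{t\cL^L}(1-P_L)$ has zero expectation in the ground state, which is stationary. It is therefore bounded by $p(t)(1-P_L)$, and $p(t+s)\le p(t)p(s)$. Since also $p\le1$, we conclude that
\[
p(t)\le L^{-\lfloor t/t_0\rfloor}\le L\,\e^{-\lambda t/9}.
\]
This is \eqref{eq:main} with $c=c_2/9$. The bound on $T_L$ follows from $\Delta_L(t)\le2\sqrt{p(t)}$.
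\end{proof}

\section{Proof of slow cooling when Condition \texorpdfstring{$\cG$}{G} fails}\label{sec:slow}

We use the Lieb--Robinson bound for dissipative dynamics \cite{Poulin,NVZ} in the following form. Suppose a generator $\cL'$ on a ring is a sum of Lindblad generators, one for each pair of neighboring sites, with completely bounded norms at most $\Gamma$. If $A$ and $O$ are supported on boundedly many sites and their supports are at distance $D$, then
\begin{equation}\label{eq:LRdiss}
\norm{[\e^{t\cL'}A,O]}\le C\norm A\norm O\,\e^{C\Gamma t-D},
\end{equation}
with $C$ independent of the dimensions of the sites.

\begin{proof}[Proof of Theorem~\ref{thm:main}\,{\rm(ii)}]
Suppose that for some bath and some $\eps\in(0,1)$ we have $T_L<L^{1-\eps}$ along a sequence $L\to\infty$. We will show that Condition $\cG$ holds. All limits below are taken along this sequence.

The difference $\rho_t-\rho'_t$ is a difference of two states multiplied by a number in $[0,\Delta_L(t)]$. Hence $\Delta_L(t+s)\le\Delta_L(t)\Delta_L(s)$, and
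\begin{equation}\label{eq:mixed}
\Delta_L(t_L)\to0\qquad\text{for }t_L=L^{1-\eps/2}.
\end{equation}
By \eqref{eq:dark}, two orthogonal vectors in $\cS_L$ would stay orthogonal forever. Thus $H^L$ has a simple ground state $\omega_L$ and a gap of at least $\eta$. Identify the ring with an interval $\La$ of $L$ sites centered at the origin. Every weak$^*$ limit point of $(\omega_L)$ is then translation invariant and satisfies \eqref{eq:gap} with $\gamma=\eta$. It therefore suffices to prove that
\begin{equation}\label{eq:unique}
\omega_L(A)\to\varphi(A)\qquad\text{for every ground state }\varphi\text{ and every local }A.
\end{equation}

Let $r=\lfloor L^{\eps/8}\rfloor$, and let $\cL'$ be obtained from \eqref{eq:LL} by replacing $K^L_{y,a}$ with $K^{(r)}_{y,a}$. Both generators give contraction semigroups, so \eqref{eq:Kr} and Duhamel's formula imply
\begin{equation}\label{eq:duh}
\norm{\e^{t_L\cL^L}A-\e^{t_L\cL'}A}=O(L^{-\infty}).
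\end{equation}

Put $A_s=\e^{s\cL'}A\in\cA_\La$. If we group the sites into arcs of length between $4r$ and $8r$, then \eqref{eq:LRdiss} applies to $\cL'$ with $\Gamma\le Cr$. For $O\in\cA_\La$ supported within distance $4r$ of the ends of $\La$, and for $0\le s\le t_L$, it gives
\begin{equation}\label{eq:seam}
\norm{[A_s,O]}\le C\norm O\,\e^{Crt_L-cL/r}=\norm O\,O(L^{-\infty}).
\end{equation}

We now estimate $\frac d{ds}\varphi(A_s)=\varphi(\cL'A_s)$ term by term.

Ground states are invariant under $\tau_t$, so $\varphi([H,A_s])=0$. The commutators $[H^L,A_s]$ and $[H,A_s]$ differ by boundedly many terms located at the ends of $\La$. Writing each of these interaction terms as a finite sum of products of one-site operators, we see from \eqref{eq:seam} that $\varphi([H^L,A_s])=O(L^{-\infty})$.

If $[y]_r$ is not contained in $\La$, then $\cD_{K^{(r)}_{y,a}}(A_s)=O(L^{-\infty})$ by \eqref{eq:D} and \eqref{eq:seam}. For the other $y$, fact (d) gives $\varphi(K_{y,a}^*K_{y,a})=0$. Writing $K'=K^{(r)}_{y,a}$ and using \eqref{eq:Kr}, we get
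\[
\abs{\varphi(\cD_{K'}(A_s))}\le2\norm A\,\norm{K'}\,\varphi(K'^*K')^{1/2}=O(L^{-\infty}).
\]

Summing these bounds, integrating over $s\in[0,t_L]$, and using \eqref{eq:duh}, we find that the restriction $\rho$ of $\varphi$ to $\cA_\La$ satisfies $\rho_{t_L}(A)\to\varphi(A)$. Since $\omega_L$ is stationary, \eqref{eq:mixed} gives $\rho_{t_L}(A)-\omega_L(A)\to0$. This proves \eqref{eq:unique}.
\end{proof}

\end{document}
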